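\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}{Hypothesis}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\bar P}
\newcommand{\bE}{\bar E}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Validity of the inelastic Boltzmann equation\\ for randomly forced hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study inelastic hard spheres in the Boltzmann--Grad scaling, with velocities forced by independent white noises. Although the particle dynamics may break down by inelastic collapse, we prove that its marginals converge in total variation, with an algebraic rate, to the solution of the inelastic Boltzmann equation. Convergence holds as long as this solution is bounded and decays faster than exponentially in velocity, for every restitution coefficient and every local rule of continuation after collapse. The noise may vanish in the limit. The proof uses the regularizing effect of the noise on the sum over collisions.
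\end{abstract}

\section{Introduction}

The inelastic Boltzmann equation on $\TT^d\times\RR^d$, $d\ge2$,
\begin{equation}\label{B}
\partial_tf+v\cdot\nabla_xf=Q(f)+\sigma^2\Delta_vf,
\end{equation}
is the basic kinetic model of a dilute granular gas. Given a restitution coefficient $\alpha\in(0,1]$, two velocities $v,v_*$ and a unit vector $\omega$, put $u=v-v_*$ and
\begin{equation}\label{rule}
v'=v-\tfrac{1+\alpha}{2}(u\cdot\omega)\omega,\qquad v_*'=v_*+\tfrac{1+\alpha}{2}(u\cdot\omega)\omega .
\end{equation}
Then $Q=Q_0$, where for $\eps\ge0$
\[
\langle Q_\eps(f),\varphi\rangle=\int(u\cdot\omega)_-\,f(x,v)f(x-\eps\omega,v_*)\,[\varphi(x,v')-\varphi(x,v)]\,d\omega\,dv_*\,dv\,dx .
\]
The diffusion represents the random forcing that keeps the gas from cooling down \cite{WM,vNE,GPV}. Equation \eqref{B} is meant to describe $N$ spheres of diameter $\eps$, with $N\eps^{d-1}=1$, which collide according to \eqref{rule} and otherwise follow the \emph{free motion}
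\begin{equation}\label{free}
dX_i=V_i\,dt,\qquad dV_i=\sqrt2\,\sigma\,dW_i ,
\end{equation}
where the $W_i$ are independent Brownian motions.

For $\alpha=1$ and $\sigma=0$ this description was justified for short times by O.E.~Lanford \cite{L}, see also \cite{GST}, and over the lifespan of a regular solution by Y.~Deng, Z.~Hani and X.~Ma \cite{DHM}. For $\alpha<1$ its justification is an open problem of granular kinetic theory; see the survey of C.~Villani \cite{V}. The dynamics does not preserve the Liouville measure and has no Gibbs state. It may even cease to exist, because infinitely many collisions can occur in finite time \cite{ZK,DV}, and random forcing does not exclude this \emph{inelastic collapse} \cite{CSB}. The derivations known to us concern Kac-type models, where collisions are decided at random \cite{MMW}, or the linear problem of one particle among fixed obstacles \cite{DN}.

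Here we derive \eqref{B} from the forced spheres, for every $\alpha$ and with no smallness condition on time or data. The assumption on the solution is
\[
f(t,x,v)\le C_0e^{-a|v|^p}\quad\text{on }[0,T],\qquad\text{for some }p>1 .
\]
It involves no derivatives and allows the tails $e^{-a|v|^{3/2}}$ of heated granular gases. The spheres may be continued after collapse by any rule that is local and creates no energy. We may also let $\sigma\to0$, provided $N\sigma^{2d}\to\infty$, and obtain the equation of a freely cooling gas. We are not aware of an earlier derivation of the nonlinear equation from inelastic hard spheres, even for short times.

The main idea has an analogue in the work of F.~Flandoli, M.~Gubinelli and E.~Priola \cite{FGP} on the transport equation. Their It\^o--Tanaka trick writes the integral of a rough function $\psi$ along a diffusion $Z$ as
\begin{equation}\label{IT}
\int_0^\tau\psi(s,Z_s)\,ds=F(0,Z_0)+\text{martingale},
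\end{equation}
where $F$ solves the backward Kolmogorov equation with source $\psi$ and is much more regular than $\psi$. A sum over collisions is an integral of this kind, in which $\psi$ is a measure carried by the contact sphere. Without noise, $F$ is concentrated on a cylinder of radius $\eps$. Whether two spheres collide then depends on their positions at the scale $\eps$, and one is led to follow the whole history of collisions. With noise, if we leave out the contacts in a short \emph{waiting phase} of length $h$, then $F$ is spread over the scale $\sigma h^{3/2}$, which is far above the distance between particles. Hence, \emph{conditionally on the entire past}, the sum over collisions is a smooth function of the configuration plus a small fluctuation.

In our proof, $F$ is computed from the Gaussian kernel and the fluctuation is estimated by its variance. To iterate this over many time steps we need two more facts.
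\begin{itemize}
\item[(i)] One can keep a population of \emph{good} spheres whose smoothed density stays below $f$, and discard the others. Discarded spheres remain in the system and may collapse or form clusters. We prove that their energy is controlled by their number.
\item[(ii)] A discarded sphere cannot aim at the good ones, since it learns nothing about their recent noise before touching them. Therefore the number of discarded spheres obeys a linear Gronwall inequality. The same argument shows that contacts in the next waiting phase are rare.
\end{itemize}

That a weak noise can supply the ergodicity missing from a Hamiltonian system is an idea of S.~Olla, S.R.S.~Varadhan and H.T.~Yau \cite{OVY}. F.~Rezakhanlou \cite{R} studied Boltzmann--Grad limits for elastic models with randomized collisions. Velocity diffusion has also been exploited in mean-field limits with singular forces \cite{BJS,FW}. In (ii) we compare the system with the one from which a particle has been removed, as in the cavity method for spin glasses. We also use Rice's formula, the Efron--Stein inequality and Marton's sequential coupling.

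The case $\sigma=0$ at the particle level is not covered. In particular our theorem does not contain \cite{DHM}, and the unforced inelastic problem remains open.

\paragraph{Plan.} Section~\ref{s:main} contains the hypotheses and the main theorem. Section~\ref{s:IT} treats sums over contacts along a free motion. Good spheres are introduced in Section~\ref{s:good} and followed over one time step in Section~\ref{s:step}. The theorem is proved in Section~\ref{s:proof}, and Section~\ref{s:ex} gives examples. The Appendix constructs an admissible particle dynamics.

\paragraph{Notations.} We write $z=(x,v)$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The total variation norm, which is the $L^1$ norm for densities, is $\|\cdot\|$. We fix $\bar\sigma$ and assume $0<\sigma\le\bar\sigma$. The semigroup $S_t$ of the free motion acts on measures, and $S_t^*$ on functions. Its kernel is a periodized Gaussian, so for $0<t\le1$ and $z_0=(x_0,v_0)$
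\begin{equation}\label{G}
\begin{gathered}
S_t\delta_{z_0}\le C(\sigma t)^{-2d},\qquad
\sup_x\int\langle v\rangle S_t\delta_{z_0}(x,v)\,dv\le C\langle v_0\rangle(\sigma t^{3/2})^{-d},\\
\|\nabla_xS_t\delta_{z_0}\|\le C(\sigma t^{3/2})^{-1}.
\end{gathered}
\end{equation}
The \emph{fraction} of spheres with some property is their number divided by $N$.

\section{The particle system and the main result}\label{s:main}

Two spheres are \emph{in contact} if $|X_i-X_j|\le\eps$. Besides $Z_i=(X_i,V_i)$, the state of a sphere includes a mark from a countable set. One mark is called \emph{normal}; the others may be used to record singular events. A \emph{regular collision} is a contact between two normal spheres, touching no third one, with $X_i-X_j=\eps\omega$ and $(V_i-V_j)\cdot\omega<0$. Under \eqref{rule} it lowers $|V_i|^2+|V_j|^2$ by $\frac{1-\alpha^2}{2}(u\cdot\omega)^2$. At a collision time, $V_i$ denotes the incoming velocity.

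\begin{hypothesis}\label{H1}
For each finite set $I$ of spheres and each initial state we are given a process adapted to $(W_i)_{i\in I}$. It is a Borel function of the initial state and of the noise, and commutes with relabelling. Almost surely the velocities are locally bounded and $X_i(t)=X_i(0)+\int_0^tV_i\,ds$. Moreover:
\begin{itemize}
\item[(i)] (restart) For each $t_0$, a.s.\ the process after $t_0$ is the one issued from its state at $t_0$ and driven by the increments of the noise.
\item[(ii)] (locality) Let $I$ be split into two groups, evolved separately. A.s., if no sphere of one group touches a sphere of the other during $[0,t)$, the two evolutions together give the evolution of $I$ on $[0,t]$.
\item[(iii)] (one and two spheres) One or two normal spheres obey \eqref{free} and \eqref{rule}, and stay normal, as long as their contacts are finitely many regular collisions.
\item[(iv)] (energy) If $\mathcal D(t)$ is the sum of $\frac{1-\alpha^2}{2}(u\cdot\omega)^2$ over the regular collisions before $t$, then
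\[
E\sum_{i\in I}|V_i(t)|^2+E\,\mathcal D(t)\le\sum_{i\in I}|V_i(0)|^2+2d\sigma^2|I|\,t .
\]
\end{itemize}
\end{hypothesis}

Such a dynamics exists for every $\alpha\in(0,1]$, as shown in the Appendix. To treat fixed and vanishing noise together, we allow an error term in the equation.

\begin{hypothesis}\label{H2}
The probability densities $f(t)$, $t\in[0,T]$, satisfy $f\le C_0e^{-a|v|^p}$ for some $a>0$ and $p>1$. For $0\le s\le t\le T$,
\[
\Big\|f(t)-S_{t-s}f(s)-\int_s^tS_{t-r}Q(f(r))\,dr\Big\|\le\varrho\,(t-s).
\]
\end{hypothesis}

Thus $\varrho=0$ means that $f$ is a mild solution of \eqref{B}. Put $f_0=f(0)$. At time zero all spheres are normal, independent of the noise, and have joint density
\begin{equation}\label{init}
\mathcal Z_N^{-1}\prod_{i=1}^Nf_0(z_i)\prod_{i<j}\one_{|x_i-x_j|>\eps}.
\end{equation}
Let $F_N^k(t)$ be the law of $(Z_1(t),\dots,Z_k(t))$.

\begin{theorem}\label{main}
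Assume Hypotheses \ref{H1} and \ref{H2}, let $N\eps^{d-1}=1$, and set
\[
\delta=(N\sigma^{2d})^{-1/(4d+6)}+\varrho .
\]
There is a constant $C$, depending only on $d,\alpha,\bar\sigma,T,C_0,a,p$, such that
\[
\sup_{t\le T}\|F_N^k(t)-f(t)^{\otimes k}\|\le Ck\,\delta^{1/4},\qquad1\le k\le N .
\]
Moreover, with probability at least $1-C\delta^{1/4}$, the contacts of a given sphere during $[0,T]$ are finitely many regular collisions.
\end{theorem}

\begin{corollary}
Assume Hypothesis \ref{H1}, and let $f\in C([0,T];L^1)$ be a family of probability densities with $f\le C_0e^{-a|v|^p}$, $p>1$.
\begin{itemize}
\item[(i)] If $\sigma>0$ is fixed and $f$ is a mild solution of \eqref{B}, then $F_N^k(t)\to f(t)^{\otimes k}$ in total variation, uniformly on $[0,T]$, at the rate $N^{-1/(16d+24)}$.
\item[(ii)] If $\partial_tf+v\cdot\nabla_xf=Q(f)$ and $\Delta_vf\in L^\infty(0,T;L^1)$, the same convergence holds, at the rate $\delta^{1/4}$, whenever $\sigma=\sigma_N\to0$ and $N\sigma_N^{2d}\to\infty$.
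\end{itemize}
\end{corollary}

In case (ii), Duhamel's formula gives Hypothesis \ref{H2} with $\varrho=\sigma^2\|\Delta_vf\|_{L^\infty L^1}$. So both parts follow from Theorem \ref{main}.

\section{Sums over contacts along a free motion}\label{s:IT}

The next lemma computes the first term of \eqref{IT} when the source lives on a moving sphere.

\begin{lemma}\label{rice}
Let $y:[s_0,s_1]\to\TT^d$ be Lipschitz and $\eps<1/2$.
\begin{itemize}
\item[(i)] For every Lipschitz path $\gamma$, the set of $x\in\TT^d$ such that $|x+\gamma(s)-y(s)|=\eps$ for some $s\in[s_0,s_1]$ has measure at most $C\eps^{d-1}\int_{s_0}^{s_1}|\dot\gamma-\dot y|\,ds$.
\item[(ii)] Let $(x(s),v(s))$ be a free motion whose state at $s_0$ has a density $g$, possibly of mass less than one. Put $g_s=S_{s-s_0}g$ and $W^s=W(s+\cdot)-W(s)$. Let $\mathcal C$ be the set of times $s\in(s_0,s_1]$ at which $x(s)=y(s)+\eps\omega_s$ with $|\omega_s|=1$. For Borel $\psi\ge0$,
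\begin{multline}\label{riceeq}
E\sum_{s\in\mathcal C}\psi(s,\omega_s,v(s),W^s)\\
=\eps^{d-1}\int_{s_0}^{s_1}\!\!\iint|(v-\dot y(s))\cdot\omega|\,g_s(y(s)+\eps\omega,v)\,E\psi(s,\omega,v,W)\,d\omega\,dv\,ds .
\end{multline}
\end{itemize}
\end{lemma}

\begin{proof}
The Lipschitz map $(s,\omega)\mapsto y(s)+\eps\omega-\gamma(s)$ has Jacobian $\eps^{d-1}|(\dot\gamma-\dot y)\cdot\omega|$, so (i) follows from the area formula.

For (ii), fix the initial velocity $v_0$ and the Brownian path. Then $x(s)=x_0+\gamma(s)$ with $\dot\gamma(s)=v(s)$, and $\gamma$ does not depend on $x_0$. By the area formula in $x_0$, the left side of \eqref{riceeq} equals
\[
\eps^{d-1}\int_{s_0}^{s_1}\!\!\iint E\Big[g(y(s)+\eps\omega-\gamma(s),v_0)\,|(v(s)-\dot y(s))\cdot\omega|\,\psi(s,\omega,v(s),W^s)\Big]dv_0\,d\omega\,ds .
\]
For fixed $s$, the path $W^s$ is independent of $(\gamma(s),v(s))$. Also $\int E[g(x-\gamma(s),v_0)\phi(v(s))]\,dv_0=\int g_s(x,v)\phi(v)\,dv$ for every $\phi\ge0$. This gives \eqref{riceeq}.
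\end{proof}

We record what is needed about the initial law.

\begin{lemma}\label{start}
For large $N$ and $t\le1$, a given sphere has a contact during $[0,t]$ with probability at most $Ct$. Moreover there are independent $\bar Z_1,\dots,\bar Z_N$ with density $f_0$ such that $P(\bar Z_i\ne Z_i(0))\le C\eps$ for each $i$.
\end{lemma}

\begin{proof}
The spatial density of $f_0$ is bounded and $N\eps^d=\eps$. Hence under \eqref{init} the conditional density of $Z_i(0)$, given all the other spheres, is at most $(1+C\eps)f_0$. The same bound then holds given $Z_1(0),\dots,Z_{i-1}(0)$ only, and successive maximal couplings produce the $\bar Z_i$.

By locality, the first contact of sphere $i$ is the first time its free motion touches the system evolved without it. Condition on that system and apply Lemma \ref{rice}(ii) to each of its paths. The probability is at most $C\eps^{d-1}\sum_{k\ne i}\int_0^tE(1+|V_k|)\,ds$, where $V_k$ refers to the system without $i$. This is at most $Ct$ by Hypothesis \ref{H1}(iv).
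\end{proof}

\section{Good spheres}\label{s:good}

From now on $\delta$ is small, since otherwise Theorem \ref{main} is trivial. We may assume $p\le2$. Then there is $M(v)=Ce^{-a'|v|^p}$ such that $S_rf(t)\le M$ for all $r\in[0,1]$ and $t\le T$. Take $\tau\in[\delta,2\delta]$ and put
\[
t_n=n\tau,\qquad h=\tau^2,\qquad\eta=\tau^{1/3},\qquad\eta'=7\eta/\alpha .
\]
Choose $R=L(\log1/\tau)^{1/p}$, with the constant $L$ so large that $\int_{|v|>R}\langle v\rangle^2M\,dv\le\tau^2$. Powers of $R$ are negligible against any negative power of $\tau$. Since $N\sigma^{2d}\ge\tau^{-4d-6}$ and $\eps\le N^{-1/d}\le\sigma^2\tau^4$, we have
\begin{equation}\label{scales}
N^{-1}(\sigma h)^{-2d}\le\tau^6,\qquad N^{-1}(\sigma h^{3/2})^{-d}\le C\tau,\qquad\eps(\sigma h^{3/2})^{-1}\le C\tau .
\end{equation}

Let $U_{i,n}$ be independent uniform variables on $(0,1)$, independent of everything else. Let $\mathcal F_s$ be generated by the initial data, the noise up to time $s$, and the $U_{i,n}$ with $t_n+h\le s$. Spheres will be \emph{discarded} as time goes on. This is only bookkeeping and does not affect the dynamics. A sphere is \emph{good} at time $s$ if it has not been discarded in $[0,s]$. Let $I_n$ be the set of good spheres at time $t_n$, and put
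\begin{equation}\label{gn}
\mu_n=\frac1N\sum_{i\in I_n}\delta_{Z_i(t_n)},\qquad g^{(n)}=\min\big(S_h\mu_n,\ f(t_n+h)\one_{|v|\le R}\big),\qquad a_n=\frac{g^{(n)}}{S_h\mu_n},
\end{equation}
with $0/0=0$.

\begin{definition}\label{def}
A regular collision at a time $s\in(t_n+h,t_{n+1})$ is \emph{clean} if both spheres are good before $s$, neither had a contact in $[t_n,s)$, and $u\cdot\omega<-\eta'$. Sphere $i$ is discarded at the first time $\theta_i$ at which one of the following happens:
\begin{itemize}
\item[(a)] the time is $0$ and $|V_i(0)|>R$;
\item[(b)] the time is $s\in[t_n,t_{n+1}]$ and $\sqrt2\sigma|W_i(s)-W_i(t_n)|=\eta$;
\item[(c)] the time is $t_n+h$ and $U_{i,n}>a_n(Z_i(t_n+h))$;
\item[(d)] it has a contact which is not a clean collision;
\item[(e)] the time is in $(t_n+h,t_{n+1}]$, and its partner in a clean collision of that interval is discarded.
\end{itemize}
\end{definition}

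The definition is inductive in $n$, and the $\theta_i$ are stopping times. Apply Hypothesis \ref{H1}(i)--(iii) at each $t_n$ to single spheres and to pairs. We see that up to $\theta_i$ sphere $i$ is normal and moves freely, apart from at most one clean collision per step. If it survives (c), its speed at $t_n+h$ is at most $R$. Collisions do not increase energy, so, except in case (a),
\begin{equation}\label{speed}
|V_i(s)|\le\sqrt2(R+3\eta)+3\eta\le2R\qquad\text{for }s\le\theta_i .
\end{equation}
Let $m(s)$ be the expected fraction of spheres discarded in $[0,s]$, and $m_n=m(t_n+h)$.

\begin{lemma}\label{energy}
For $s\le T$,
\[
\frac1NE\sum_i|V_i(s)|^2\one_{\theta_i\le s}\le CR^2m(s)+C\tau^2 .
\]
\end{lemma}

\begin{proof}
By (e), a clean collision takes place strictly before the discarding time of one partner if and only if it does so for the other. Let $\mathcal D'(s)\le\mathcal D(s)$ be the energy lost in such collisions before $s$. It\^o's formula gives
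\[
E\sum_i|V_i(s\wedge\theta_i)|^2+E\,\mathcal D'(s)=E\sum_i|V_i(0)|^2+2d\sigma^2E\sum_i(s\wedge\theta_i).
\]
Subtracting this from Hypothesis \ref{H1}(iv), we get
\[
E\sum_i|V_i(s)|^2\one_{\theta_i\le s}\le E\sum_i|V_i(\theta_i)|^2\one_{\theta_i\le s}+2d\sigma^2TNm(s).
\]
Now use \eqref{speed}. The spheres discarded by (a) contribute at most $CN\tau^2$, by the choice of $R$.
\end{proof}

\section{Estimates on one time step}\label{s:step}

Fix $n$ with $t_{n+1}+h\le T$. In this section time is counted from $t_n$, and $\bP,\bE$ denote conditioning on $\mathcal F_{t_n}$. The indices $i,j$ run over $I_n$, and $k$ over all spheres. We write $\cG_i$ for the $\sigma$-field generated by $\mathcal F_{t_n}$ and by the $W_k,U_{k,n}$ with $k\ne i$, and define $\cG_{ij}$ in the same way with $k\neq i,j$.

\subsection{Free copies}

Let $\zeta_i=(x_i,v_i)$ be the free motion issued from the state of sphere $i$ at time $0$ and driven by $W_i$. Let $s_i>0$ be the first contact time of sphere $i$. Then $Z_i=\zeta_i$ on $[0,s_i]$.

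Call $i$ \emph{accepted} if $U_{i,n}\le a_n(\zeta_i(h))$. Call it \emph{tame} if the event in (b) occurs neither in this step nor in the next. Then $\bP(i\text{ is not tame})\le Ce^{-c\tau^{-1/3}}\le C\tau^2$, and for tame $i$ the oscillation of $v_i$ on $[0,\tau+h]$ is at most $3\eta$. Put $\chi_i=1$ if $i$ is accepted and tame, and $\chi_k=0$ for all other spheres. Under $\bP$ the pairs $(\zeta_i,\chi_i)$ are independent.

For $s\in[h,\tau+h]$ let $g_s^i$ be the density of $\zeta_i(s)$ on the event that $i$ is accepted. By \eqref{gn}, \eqref{G}, \eqref{scales} and \eqref{speed},
\begin{equation}\label{dens}
g_s:=\frac1N\sum_ig_s^i=S_{s-h}g^{(n)}\le M,\qquad\eps^{d-1}\sup_x\int\langle v\rangle g_s^i(x,v)\,dv\le CR\tau .
\end{equation}
For a Lipschitz path $y$ put
\[
\Phi_i(s;y)=\eps^{d-1}\iint|(v-\dot y(s))\cdot\omega|\,g_s^i(y(s)+\eps\omega,v)\,d\omega\,dv .
\]
By Lemma \ref{rice} this is the rate at which the accepted copy $\zeta_i$ reaches distance $\eps$ from $y$. From \eqref{dens} and $N\eps^{d-1}=1$,
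\begin{equation}\label{flux}
\sum_i\Phi_i(s;y)\le C(1+|\dot y(s)|),\qquad\Phi_i(s;y)\le CR\tau\,(1+|\dot y(s)|).
\end{equation}

Suppose that $i\ne j$, $\chi_i=\chi_j=1$, and $x_i(s)-x_j(s)=\eps\omega$ at some $s\in(h,\tau)$. Put $u=v_i(s)-v_j(s)$. We say that the copies \emph{graze} if $|u\cdot\omega|\le\eta'$, and that they \emph{meet} if $u\cdot\omega<-\eta'$. Let $\xi_{ij}$ be the indicator that they meet, $D_i=\sum_j\xi_{ij}$, and $D_i^0$ the number of copies grazing $\zeta_i$.The relative velocity oscillates by at most $6\eta<\eta'$, and displacements are at most $CR\tau\ll1$. So a meeting is the first contact of the two copies, and its time is unique. Let $\zeta_i^j,\zeta_j^i$ be the paths obtained by applying \eqref{rule} at that time and continuing freely. The outgoing normal velocity exceeds $7\eta$, so these paths do not touch again up to time $\tau+h$. Their speeds are at most $2R$.

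\begin{lemma}\label{moments}
We have
\[
\bE D_i\le CR\tau,\qquad\bE D_i^0\le C\tau\eta,\qquad\bE[D_i(D_i-1)]+\bE\big[\bE(D_i|\cG_i)^2\big]\le CR^2\tau^2 .
\]
\end{lemma}

\begin{proof}
Condition on $(\zeta_i,\chi_i)$ with $\chi_i=1$, and take $y=x_i$ in \eqref{flux}. The $\xi_{ij}$ are then independent, and their means add up to at most $CR\tau$. This bounds $\bE D_i$ and $\bE[D_i(D_i-1)]$. Restricting \eqref{riceeq} to $|u\cdot\omega|\le\eta'$ bounds $\bE D_i^0$.

Finally, $\bE(D_i|\cG_i)$ is the sum over $j$ of the independent variables $\bE(\xi_{ij}|\zeta_j,\chi_j)$. Each is at most $CR^2\tau^2$ by the second bound in \eqref{flux}, and their means add up to at most $CR\tau$. So its second moment is at most $CR^2\tau^2+CR^3\tau^3$.
\end{proof}

\subsection{Exceptional contacts}

Call sphere $k$ \emph{fresh} at time $s$ if $\chi_k=1$ and it has had no contact in $[0,s)$. Consider the following events.
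\begin{itemize}
\item[$A_i$:] $\chi_i=1$, and either $s_i\in[\tau,\tau+h]$, or $s_i\in(h,\tau)$ and at time $s_i$ sphere $i$ touches a sphere that is not fresh.
\item[$A_{ij}$:] $\xi_{ij}=1$, and the first contact of $i$ or $j$ with a third sphere occurs between the meeting time and $\tau+h$, endpoints included.
\end{itemize}
Call $i$ \emph{exceptional} if $A_i$ occurs, or $D_i^0\ge1$, or $A_{ij}$ occurs for some $j$.

\begin{lemma}\label{class}
Suppose that $\chi_i=1$, $s_i>h$ and $i$ is not exceptional. Then $i$ has no contact in $[\tau,\tau+h]$, and it is not discarded in $[0,\tau+h]$, except possibly by (c) at time $\tau+h$. Either it has no contact in $[0,\tau+h]$, or it has exactly one. In the latter case the contact is a clean collision with some $j$ such that $\xi_{ij}=1$, and $(Z_i,Z_j)=(\zeta_i^j,\zeta_j^i)$ on $[0,\tau+h]$.
\end{lemma}

\begin{proof}
If $s_i>\tau+h$ the claim is clear. Otherwise, as $A_i$ fails, $s_i\in(h,\tau)$ and $i$ touches a fresh sphere $j$. Both follow their copies up to $s_i$, so $u\cdot\omega\le0$ at that time. Since the copies do not graze, they meet. Since $A_{ij}$ fails, neither sphere touches a third one up to $\tau+h$. So the collision is clean, and Hypothesis \ref{H1}(ii)--(iii) gives the rest.
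\end{proof}

We introduce three expected fractions of spheres, all counted within $I_n$:
\begin{itemize}
\item $\ell_n$, the expected fraction of exceptional spheres;
\item $b_n$, the expected fraction of spheres with $s_i\le h$;
\item $r_n=E\|S_h\mu_n-g^{(n)}\|$, the expected fraction of spheres that are not accepted.
\end{itemize}
A sphere that is good at time $h$ is accepted and has $s_i>h$. Hence Lemma \ref{class} gives
\begin{equation}\label{book}
m_{n+1}\le m_n+\ell_n+r_{n+1}+C\tau^2,\qquad b_{n+1}\le\ell_n+C\tau^2 .
\end{equation}

\begin{proposition}\label{exc}
We have
\[
\ell_n\le\tfrac1{40}(r_n+b_n)+CR\tau\,m_{n+1}+C\tau^{4/3}.
\]
\end{proposition}

\begin{proof}
Put $\kappa=1/200$ and $\lambda_i=\bP(\chi_i=0\text{ or }s_i\le h)$. Then
\[
\frac1NE\sum_i\lambda_i\le r_n+b_n+C\tau^2 .
\]

\textbf{Step 1} (removing one sphere). Let $X^{(i)}$ be the system restarted at time $0$ without sphere $i$. It is $\cG_i$-measurable. By locality, $s_i$ is the first time $\zeta_i$ touches it. On $\{s_i\ge s\}$ it agrees with the true system on $[0,s]$, and the same spheres $k\neq i$ are fresh at time $s$ in both.

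For $s<\tau$ let $B_s$ be the set of spheres that are not fresh at time $s$. For $s\ge\tau$ let $B_s$ be the set of all spheres. Define $B_s^{(i)}$ in the same way in the system without $i$, and put
\[
\phi_i(s)=\sum_{k\in B_s^{(i)}}\Phi_i(s;X_k^{(i)}),\qquad q_i(s)=\bP(s_i\ge s\,|\,\cG_i).
\]
The function $q_i$ is nonincreasing and left continuous, with $q_i(0)=1$. Set
\[
s^*=\sup\{s\le\tau+h:\ q_i(s)\ge\kappa\},\qquad\Psi_i=\int_h^{s^*\vee h}\phi_i(s)\,ds .
\]
Both are $\cG_i$-measurable. Lemma \ref{rice}(ii), applied conditionally on $\cG_i$ to each path $X_k^{(i)}$, gives $\bP(A_i,\ s_i\le s^*|\cG_i)\le\Psi_i$. If $s^*<\tau+h$, then $\bP(s_i>s^*|\cG_i)\le\kappa$. Therefore
\begin{equation}\label{s1}
\bP(A_i)\le\bE\Psi_i+\kappa\,\bP(s^*<\tau+h).
\end{equation}

If $\chi_i=1$, $h<s_i\le\tau+h$ and $A_i$ fails, then $\zeta_i$ meets or grazes another copy. So on $\{s^*<\tau+h\}$,
\[
\tfrac12\le\bP(s_i\le s^*|\cG_i)\le\Big[\bP(\chi_i=0\text{ or }s_i\le h\,|\,\cG_i)+\Psi_i+\bE(D_i^0|\cG_i)\Big]+\bE(D_i|\cG_i).
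\]
Either the bracket or the last term is at least $1/4$. We use the first moment of the former and the second moment of the latter. By Lemma \ref{moments},
\begin{equation}\label{s2}
\bP(s^*<\tau+h)\le4\lambda_i+4\bE\Psi_i+C\tau^{4/3}.
\end{equation}

\textbf{Step 2} (back to the true system). The paths entering $\phi_i$ depend on $i$, so \eqref{flux} cannot yet be used. However, $q_i\ge\kappa$ up to time $s^*$, and
\[
\bE[q_i(s)\phi_i(s)]=\bE[\one_{s_i\ge s}\,\phi_i(s)]\le\bE\sum_{k\in B_s}\Phi_i(s;X_k).
\]
On the right the paths are the same for all $i$. Summing over $i$ and using \eqref{flux},
\[
\sum_iE\Psi_i\le C\int_h^{\tau+h}E\sum_{k\in B_s}(1+|V_k(s)|)\,ds .
\]
For $s\ge\tau$ the integrand is at most $CN$, by Hypothesis \ref{H1}(iv).

For $h<s<\tau$, a sphere of $B_s$ is discarded or good. For the discarded ones we use $1+|V|\le2R+|V|^2/R$ and Lemma \ref{energy}. They contribute at most $CN(Rm_{n+1}+\tau^2)$. A good sphere $k\in B_s$ has speed at most $2R$. Moreover, either $D_k\ge1$, or $k$ is not tame, or $k$ is the partner of a sphere that is not tame. So the good ones contribute at most $CNR^2\tau$. Together with \eqref{s1} and \eqref{s2}, this gives
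\begin{equation}\label{Ai}
\frac1N\sum_iP(A_i)\le4\kappa(r_n+b_n)+CR\tau\,m_{n+1}+C\tau^{4/3}.
\end{equation}

\textbf{Step 3} (removing two spheres). For a Lipschitz path $y$, let $\Gamma_{ij}(y)$ be the $\bP$-probability that $\xi_{ij}=1$ and that $\zeta_i^j$ is at distance exactly $\eps$ from $y$ at some time between the meeting and $\tau+h$.

Apply \eqref{riceeq} to $\zeta_i$ with the path $x_j$, then integrate over $\zeta_j$ and sum over $i\ne j$. By \eqref{dens}, the meetings have intensity at most
\[
N^2\eps^{d-1}|u|\,M(v)M(v_*)\,ds\,d\omega\,dx\,dv\,dv_* ,
\]
where $x=x_i(s)$, $v=v_i(s)$ and $v_*=v_j(s)$. Fix $s,\omega,v,v_*$ and the later increments of $W_i$. The outgoing path is then $x+\gamma$, with $\gamma$ independent of $x$, so Lemma \ref{rice}(i) bounds the integral in $x$. Since $N\eps^{d-1}=1$, we obtain
\begin{equation}\label{Gam}
\sum_{i\ne j}\Gamma_{ij}(y)\le C\tau\int_0^{\tau+h}(1+|\dot y|)\,ds .
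\end{equation}

Let $X^{(ij)}$ be the system restarted without $i$ and $j$, and put $p_{ij}=\bE\xi_{ij}$. By locality and independence,
\[
\bP(A_{ij}|\cG_{ij})\le\min\Big(p_{ij},\ \sum_{k\ne i,j}(\Gamma_{ij}+\Gamma_{ji})(X_k^{(ij)})\Big).
\]
Let $q_{ij}=\bP(s_i\wedge s_j>\tau+h\,|\,\cG_{ij})$ and $\pi_i=\bP(s_i\le\tau+h)$. We use the first bound on $\{q_{ij}<1/2\}$, an event of probability at most $2(\pi_i+\pi_j)$. On its complement we use the second bound, multiplied by $2q_{ij}\ge1$. On $\{s_i\wedge s_j>\tau+h\}$ the system $X^{(ij)}$ agrees with the true one. Hence, as in Step 2,
\[
\bP(A_{ij})\le2p_{ij}(\pi_i+\pi_j)+2\,\bE\sum_k(\Gamma_{ij}+\Gamma_{ji})(X_k).
\]
We have $\sum_jp_{ij}\le CR\tau$ and $\pi_i\le\lambda_i+\bP(A_i)+CR\tau$. So \eqref{Gam} and Hypothesis \ref{H1}(iv) yield
\[
\frac1N\sum_{i\ne j}P(A_{ij})\le CR\tau\Big(r_n+b_n+\frac1N\sum_iP(A_i)\Big)+CR^2\tau^2 .
\]
Add this to \eqref{Ai} and to the bound on $\bE D_i^0$. The coefficient of $r_n+b_n$ is $4\kappa+CR\tau$, which is at most $1/40$ for small $\tau$.
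\end{proof}

\subsection{The collision operator}

We now show that few spheres are rejected by (c) at the next step.

\begin{proposition}\label{coll}
We have
\[
r_{n+1}\le8(b_n+\ell_n)+CR\tau\,m_n+C\tau^{4/3}.
\]
\end{proposition}

\begin{proof}
We compare $\mu_{n+1}$ with a signed measure built from the free copies alone:
\[
\tilde\mu=\frac1N\sum_i\chi_i\delta_{\zeta_i(\tau)}+\frac1N\sum_{i\ne j}\xi_{ij}\big(\delta_{\zeta_i^j(\tau)}-\delta_{\zeta_i(\tau)}\big).
\]

\textbf{Step 1} (comparison). A sphere that is not accepted contributes to neither measure. Let $K$ be the set of accepted spheres that are not tame, or have $s_i\le h$, or are exceptional. Then $E|K|\le N(b_n+\ell_n+C\tau^2)$.

The terms of $N(\tilde\mu-\mu_{n+1})$ with first index $i\in K$ have norm at most $2+2D_i$. For an accepted $i\notin K$, by Lemma \ref{class}, they have norm at most twice the number of meetings of $\zeta_i$ that are not realized as clean collisions. The same lemma shows that a meeting of $\zeta_i$ and $\zeta_j$ is realized if $i,j\notin K$ and $D_i=D_j=1$.

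Put $\Sigma=\sum_iD_i(D_i-1)$. The sum of the $D_i$ over those $i$ with $i\in K$ or $D_i\ge2$ is at most $|K|+\Sigma$. So at most $2(|K|+\Sigma)$ ordered meetings are not realized, and $N\|\tilde\mu-\mu_{n+1}\|\le8|K|+6\Sigma$. By Lemma \ref{moments},
\begin{equation}\label{c1}
E\|\tilde\mu-\mu_{n+1}\|\le8(b_n+\ell_n)+CR^2\tau^2 .
\end{equation}

\textbf{Step 2} (the fluctuation). Let $\mathcal H=L^2(\langle v\rangle^{2d}dx\,dv)$, which embeds in $L^1$. By \eqref{G}, $\|S_h\delta_z\|_{\mathcal H}^2\le CR^{2d}(\sigma h)^{-2d}$ when $|v|\le2R$. Resampling $(W_i,U_{i,n})$ changes $N\tilde\mu$ by a measure supported in $\{|v|\le2R\}$ and of norm at most $2+4(D_i+D_i')$, where $D_i'$ has the law of $D_i$. The Efron--Stein inequality in $\mathcal H$, Lemma \ref{moments} and \eqref{scales} give
\begin{equation}\label{c2}
\bE\|S_h\tilde\mu-S_h\bE\tilde\mu\|\le C\big(R^{2d}N^{-1}(\sigma h)^{-2d}\big)^{1/2}\le C\tau^2 .
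\end{equation}

\textbf{Step 3} (the mean). Let $|\varphi|\le1$, and let $\varphi_s=S^*_{\tau-s}\varphi$ be the solution of the backward Kolmogorov equation with terminal value $\varphi$. In $\langle\tilde\mu,\varphi\rangle$ we drop the requirement of tameness, and we sum over all times $s\in(h,\tau)$ at which two accepted copies are at distance $\eps$ with $u\cdot\omega<0$. Each new term uses the path deflected at that time. By \eqref{riceeq} and \eqref{flux}, the added terms have total mean at most
\[
C\tau\eta+C\tau^2+\frac CN\sum_i\bE\Big[\one_{i\text{ not tame}}\int_h^\tau\langle v_i(s)\rangle\,ds\Big]\le C\tau^{4/3}.
\]
After this change the first sum has mean $\langle S_{\tau-h}g^{(n)},\varphi\rangle$. By \eqref{riceeq} the second has mean
\[
\frac{\eps^{d-1}}N\sum_{i\ne j}\int_h^\tau\!\!\int(u\cdot\omega)_-\,g_s^i(x,v)g_s^j(x-\eps\omega,v_*)\,[\varphi_s(x,v')-\varphi_s(x,v)]\,d\omega\,dv_*\,dv\,dx\,ds .
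\]
Including the terms $i=j$ changes this by at most $CR^2\tau^2$, by \eqref{dens}. The full sum is $\int_h^\tau\langle Q_\eps(g_s),\varphi_s\rangle\,ds$, because $N\eps^{d-1}=1$. Therefore
\begin{equation}\label{c3}
\Big\|S_h\bE\tilde\mu-S_\tau g^{(n)}-\int_h^\tau S_{\tau+h-s}Q_\eps(g_s)\,ds\Big\|\le C\tau^{4/3}.
\end{equation}

\textbf{Step 4} (the equation). For $0\le F,G\le M$, the definition of $Q_\eps$ and the choice of $R$ give $\|Q_\eps(F)\|\le C$ and
\begin{align*}
\|Q(F)-Q(G)\|&\le CR\|F-G\|+C\tau^2,\\
\|Q_\eps(F)-Q(F)\|&\le CR\sup_{|y|\le\eps}\|F(\cdot-y,\cdot)-F\|+C\tau^2 .
\end{align*}
For $F=g_s$ with $s\ge2h$, the supremum is at most $C\tau$, by \eqref{G} and \eqref{scales}. Write $f_s=f(t_n+s)$. Hypothesis \ref{H2} and $\varrho\le\tau$ give
\[
\|f_s-g_s\|\le\|f_h-g^{(n)}\|+C\tau\qquad(h\le s\le\tau)
\]
and
\[
\Big\|f_{\tau+h}-S_\tau f_h-\int_h^{\tau+h}S_{\tau+h-s}Q(f_s)\,ds\Big\|\le\tau^2 .
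\]
We compare the last formula with \eqref{c3}. The time intervals $[h,2h]$ and $[\tau,\tau+h]$ contribute at most $Ch$, and $S_\tau g^{(n)}\le S_\tau f_h$. Hence
\begin{equation}\label{c4}
\|(S_h\bE\tilde\mu-f_{\tau+h})_+\|\le CR\tau\|f_h-g^{(n)}\|+C\tau^{4/3}.
\end{equation}
Since $g^{(n)}\le f_h$ and every sphere that is good at time $h$ is accepted,
\[
E\|f_h-g^{(n)}\|=1-E\|g^{(n)}\|\le m_n .
\]
Finally, $r_{n+1}\le E\|(S_h\mu_{n+1}-f_{\tau+h})_+\|+\tau^2$ by \eqref{gn} and the choice of $R$. The claim now follows from \eqref{c1}, \eqref{c2} and \eqref{c4}.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We return to the original time variable.

\medskip\noindent\textbf{Step 1} (the first waiting phase). Lemma \ref{start} gives $b_0\le C\tau^2$. Let $\bar\mu$ be the empirical measure of the variables $\bar Z_i$ of that lemma. Then $E\|(\mu_0-\bar\mu)_+\|\le C\eps\le C\tau^4$. The variance in $\mathcal H$ is estimated as in \eqref{c2}, which gives $E\|S_h\bar\mu-S_hf_0\|\le C\tau^2$. Also $\|S_hf_0-f(h)\|\le Ch$. Hence $r_0\le C\tau^2$. Taking (a) and (b) into account, $m_0\le C\tau^2$ as well.

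\medskip\noindent\textbf{Step 2} (iteration). Let $t_{n+1}+h\le T$, and put
\[
\Lambda=\sum_{l=0}^n\ell_l,\qquad Y=\tau^{1/3}+R\tau\sum_{l=0}^{n+1}m_l .
\]
Summing the second inequality of \eqref{book} and Proposition \ref{coll} over the steps, we find
\[
\sum_{l=0}^{n+1}b_l\le\Lambda+CY,\qquad\sum_{l=0}^{n+1}r_l\le16\Lambda+CY .
\]
Proposition \ref{exc} then gives $\Lambda\le\frac{17}{40}\Lambda+CY$, so that $\Lambda\le CY$. By the first inequality of \eqref{book}, $m_{n+1}\le CY$. Since $CR\tau\le1/2$, the discrete Gronwall lemma yields
\begin{equation}\label{final}
m_n\le C\tau^{1/3}e^{CRT}\le C\delta^{1/4}\qquad\text{whenever }t_n+h\le T .
\end{equation}
The last inequality holds because $p>1$, so that $R=o(\log1/\tau)$.

\medskip\noindent\textbf{Step 3} (the marginals). Let $t\in[2\delta,T]$. The intervals $[n\delta+\delta^2,\,2n\delta+4\delta^2]$, $n\ge1$, cover $[2\delta,\infty)$. So we can choose $\tau\in[\delta,2\delta]$ and $n$ with $t=t_n+h$.

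Let $\nu$ be the law of $(Z_1(t),\dots,Z_k(t))$ restricted to the event that these $k$ spheres are good at time $t$. Then $\nu\le F_N^k(t)$, and $\|\nu\|\ge1-km_n$ by symmetry. On that event the $k$ spheres belong to $I_n$, are accepted, and coincide with their free copies, which are independent given $\mathcal F_{t_n}$. Put $(N)_k=N(N-1)\cdots(N-k+1)$. Using symmetry again,
\[
(N)_k\,\nu\le E\sum_{\substack{i_1,\dots,i_k\in I_n\\ \text{distinct}}}g_h^{i_1}\otimes\dots\otimes g_h^{i_k}\le N^kE\,(g^{(n)})^{\otimes k}\le N^kf(t)^{\otimes k}.
\]
Thus $(N)_kN^{-k}\nu$ lies below both $F_N^k(t)$ and $f(t)^{\otimes k}$, and
\[
\|F_N^k(t)-f(t)^{\otimes k}\|\le2km_n+2\min(k^2/N,1)\le2km_n+2kN^{-1/2}\le Ck\,\delta^{1/4}.
\]
Taking $t=T$, \eqref{final} also proves the second assertion of the theorem, because a good sphere has had only finitely many contacts, all of them clean collisions.

For $t\le2\delta$, Lemma \ref{start} gives $\|F_N^k(t)-(S_tf_0)^{\otimes k}\|\le Ck(t+\eps)$, and Hypothesis \ref{H2} gives $\|S_tf_0-f(t)\|\le Ct$. This settles the remaining times.\ \rule{0.5em}{0.5em}

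\section{Examples}\label{s:ex}

\subsection{Inhomogeneous data}

Let $G_\beta=e^{-\beta|v|^2}$. Because \eqref{rule} does not increase energy, the gain and loss parts of $Q(G_\beta)$ are bounded by $C\langle v\rangle G_\beta$. Moreover $S_tG_\beta\le G_{\beta-4\beta^2\sigma^2t}$. These are the bounds needed for the classical local existence argument in Gaussian weights with decreasing exponent; see \cite{GST} for this method. For any $f_0\le CG_\beta$ it provides a solution of \eqref{B} satisfying Hypothesis \ref{H2} with $p=2$ for some $T>0$. Theorem \ref{main} applies to this solution, and continues to apply as long as a bound with some $p>1$ persists.

\subsection{The heated steady state}

Let $d=3$ and $\alpha\in(0,1)$, and fix $\sigma>0$. By \cite{GPV}, equation \eqref{B} has a spatially homogeneous stationary solution $f_\infty$ of unit mass in the Schwartz class. By \cite{BGP}, the supremum of the $r$ for which $\int f_\infty e^{r|v|^{3/2}}dv<\infty$ is positive and finite. In particular $f_\infty$ is not Maxwellian.

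Since $f_\infty$ is Lipschitz, it is at least $f_\infty(v)/2$ on a ball around $v$ of radius $\min(1,cf_\infty(v))$. The integral bound therefore implies $f_\infty\le C_0e^{-a|v|^{3/2}}$ for some $a>0$. So Hypothesis \ref{H2} holds with $\varrho=0$ for every $T$. Started from \eqref{init} with $f_0=f_\infty$, the spheres remain asymptotically independent with law $f_\infty$ on every bounded time interval. This holds however inelastic the collisions are, and the expected fraction of spheres involved in a collapse tends to zero.

\appendix
\section{An admissible dynamics}

We use two marks, normal and \emph{frozen}. A frozen sphere has zero velocity and is ignored by the others. Normal spheres move freely until two of them are in contact. At that time, each incoming pair at distance exactly $\eps$ that touches no other normal sphere collides according to \eqref{rule}. Every other normal sphere in contact with a normal sphere is frozen. Since $\alpha>0$, the colliding pairs separate, so the next contact time is strictly larger.

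Suppose that the contact times accumulate at $t^*$. The spheres that have collided infinitely often are frozen at $t^*$. The other normal spheres move freely just before $t^*$, and the construction is restarted from $t^*$. This can happen at most $|I|$ times.

Collisions and freezing do not increase energy. By It\^o's formula, $\sum_i|V_i(t)|^2+\mathcal D(t)$ is therefore bounded by $\sum_i|V_i(0)|^2+2d\sigma^2|I|t$ plus a continuous local martingale starting from zero. Stop when the energy reaches a level $\mathcal E$. The probability that this happens before a given time is $O(1/\mathcal E)$. So the velocities are a.s.\ locally bounded, and the positions have limits at each accumulation time. Letting $\mathcal E\to\infty$, Fatou's lemma gives Hypothesis \ref{H1}(iv). Properties (i)--(iii) hold by construction.

\end{document}
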